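\documentclass[centertags]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ga}{\Gamma}
\newcommand{\ep}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}

\begin{document}

\title{Poincar\'e series as Green functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Poincar\'e series of any non-elementary discrete group of
divergence type acting on a proper CAT($-1$) space is, term by term, the Green
function of a symmetric random walk. Likewise, every geometric strongly
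hyperbolic metric on a hyperbolic group is a Green metric, after scaling and
adding a constant. We deduce that normal subgroups with divergent Poincar\'e
series have quotients which are locally virtually $\Z^k$ with $k\le2$, and we
obtain a cogrowth formula, up to constants, in variable curvature. The proof
carries the positive spike decomposition of Connell and Muchnik from the
boundary into the interior.
\end{abstract}
\maketitle

\section{Introduction.}

Much of what is known about Poincar\'e series of Kleinian groups comes from the
Laplacian. On $\mathbb H^n$, the Green function of $\Delta+s(n-1-s)$ decays like
$e^{-sd(x,y)}$ for $s\ge(n-1)/2$. Sullivan \cite{Su} used this to translate
critical exponents into eigenvalues and divergence into recurrence. On free
groups, Grigorchuk's cogrowth formula \cite{Gr} does the same with the simple
random walk. In variable curvature the translation breaks down, because the
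Green function of Brownian motion no longer has the decay of the terms of the
Poincar\'e series.

This leaves the problem of finding a substitute: is there a reversible Markov
process whose Green function is the Poincar\'e series? For hyperbolic groups it
is the problem of deciding which metrics are Green metrics in the sense of
\cite{BHM}. Three partial answers are known. The discretization of Brownian
motion \cite{LS,BL} gives a symmetric random walk, but its Green function is the
Brownian one. Connell and Muchnik \cite{CM1,CM2} realized Patterson--Sullivan
and Gibbs measures of cocompact groups as harmonic measures, and Li's appendix
to \cite{LNP} obtains an exponential moment for convex cocompact Kleinian
groups. These constructions do not provide symmetry or prescribe the Green
function. Most recently, Cantrell, Mart\'inez-Granado and Reyes
\cite[Theorem 8.1]{CMR} proved that Green metrics are dense among the metric
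structures of a hyperbolic group.

Here we solve the problem exactly, with no compactness or finiteness assumption
on the quotient. Let $\Ga$ act by isometries on a metric space $X$, fix
$o\in X$, and write $|g|=d(o,go)$. For a subgroup $H\le\Ga$ put
$$P_H(s)=\sum_{h\in H}e^{-s|h|},\qquad
\delta_H=\inf\{s\ge0: P_H(s)<\infty\},\qquad \delta=\delta_\Ga .$$
We always assume $\delta<\infty$. The group is of \emph{divergence type} if
$P_\Ga(\delta)=\infty$. The \emph{Green function} of a measure $\mu$ on $\Ga$ is
$G_\mu=\sum_{n\ge0}\mu^{*n}$, and $\mu$ is \emph{symmetric} if
$\mu(g)=\mu(g^{-1})$. Our main result is the following.

\begin{theorem}\label{thm:main1}
Let $\Ga$ be a non-elementary discrete group of isometries of a proper
CAT($-1$) space, of divergence type. For every sufficiently small $\ep>0$ there
is a symmetric probability measure $\mu$ with support $\Ga$ such that
$$G_\mu(g)=\ep\,e^{-\delta\, d(o,go)}\qquad\text{for all } g\ne e.$$
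The Martin boundary of $(\Ga,\mu)$ is the limit set $\Lambda$. The harmonic
measure is the Patterson--Sullivan measure $\nu_o$, and $(\Lambda,\nu_o)$ is the
Poisson boundary.
\end{theorem}

Divergence is necessary, since the Green function of a probability measure has
infinite sum. We derive Theorem \ref{thm:main1} from a statement about
\emph{regular} actions (Definition \ref{def:regular}). These include all
non-elementary discrete groups of isometries of proper CAT($-1$) spaces, and
hyperbolic groups acting on themselves with a strongly hyperbolic metric. Such
an action is \emph{quasiconvex} if the orbit is roughly geodesic, as it is for
cocompact and convex cocompact groups.

\begin{theorem}\label{thm:main2}
For every regular action there is $\ep_0>0$ such that, for $0<\ep\le\ep_0$,
there is a symmetric measure $\mu$ with support $\Ga$ satisfying
\begin{equation}\label{eq:green}
G_\mu(g)=\one_e(g)+\ep\,e^{-\delta|g|}\qquad (g\in\Ga).
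\end{equation}
Its mass is $1$ if $\Ga$ is of divergence type and is less than $1$ otherwise.
If the action is quasiconvex, then $\mu$ is a probability measure and
$\mu(g)\le Ce^{-(\delta+\alpha)|g|}$ for some $C,\alpha>0$.
\end{theorem}

We give three applications. The \emph{Green metric} of $\mu$ is
$d_\mu(g,h)=-\log\big(G_\mu(g^{-1}h)/G_\mu(e)\big)$. Nica and \v Spakula
\cite{NS} showed that Green metrics of finitely supported symmetric walks on
hyperbolic groups are strongly hyperbolic. The first application is a converse.

\begin{corollary}\label{cor:metric}
Let $d$ be a left invariant strongly hyperbolic metric on a non-elementary
hyperbolic group, quasi-isometric to a word metric. For every sufficiently large
$K$ there is a symmetric probability measure $\mu$, with full support and a
finite exponential moment, such that $d_\mu(g,h)=\delta\,d(g,h)+K$ for all
$g\ne h$.
\end{corollary}

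This applies to the orbit metric of every closed negatively curved manifold.
Finite support cannot be required: for a closed hyperbolic surface the harmonic
measure of $\mu$ is Lebesgue measure, which is impossible for finitely supported
walks by B\'enard \cite{Be} and Kosenko--Tiozzo \cite{KT}.

The other applications concern subgroups. A graph is called recurrent if its
simple random walk is.

\begin{theorem}\label{thm:normal}
Let the action of $\Ga$ be regular, and let $H\le\Ga$ satisfy
$P_H(\delta)=\infty$. For every finitely generated $\Ga_0\le\Ga$, the Schreier
graph of $(H\cap\Ga_0)\backslash\Ga_0$ is recurrent. If $H$ is normal, every
finitely generated subgroup of $\Ga/H$ is virtually $\Z^k$ with $k\le2$.
\end{theorem}

\begin{theorem}\label{thm:cogrowth}
Let the action of $\Ga$ be regular and quasiconvex, and fix a finite symmetric
generating set. For $H\le\Ga$, let $p_n(H)$ be the probability that the simple
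random walk on $H\backslash\Ga$ is back at the trivial coset at time $n$, and let
$\rho_H=\limsup_n p_n(H)^{1/n}$. Then, with constants independent of $H$ and $t$,
\begin{enumerate}
\item $P_H(\delta+t)\asymp\sum_{n\ge0}(1+t)^{-n}p_n(H)$ for $0\le t\le1$;
\item $\delta-\delta_H\asymp 1-\rho_H$.
\end{enumerate}
In particular $P_H(\delta)=\infty$ if and only if $H\backslash\Ga$ is recurrent.
\end{theorem}

For non-elementary $H$ acting on a CAT($-1$) space, $P_H(\delta)=\infty$ means
that the geodesic flow of the cover is conservative and ergodic for the lifted
Bowen--Margulis measure \cite[Th\'eor\`eme 1.7]{Ro}. Earlier criteria for this
treat abelian covers \cite{Re,PS}, or use the Laplacian in constant curvature
\cite{LS,Su}. Kaimanovich \cite{Ka} obtained a recurrence criterion for the
harmonic measure class. For group extensions of Markov shifts, Jaerisch
\cite{Ja} showed that recurrence forces amenability. The qualitative part of
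(2), that $\delta_H=\delta$ exactly when $\rho_H=1$, is a theorem of Coulon,
Dal'Bo and Sambusetti \cite{CDS}; see also \cite{Br,CDST}, and \cite{Do} for
sequences of normal subgroups. To our knowledge the linear comparison is new
outside the settings of \cite{Gr,Su}.

The idea of the proof comes from \cite{CM2}. There, a positive function on the
boundary is written as a positive sum of \emph{spikes}, the Radon--Nikodym
derivatives of the group elements. Each spike is subtracted with a small
coefficient proportional to the current remainder at its center, and the
oscillation of the remainder is controlled so that it stays positive. We extend
the spikes to the interior, and make each coefficient proportional to the
\emph{final} remainder. The decomposition then becomes a symmetric linear
system, whose solution gives both the symmetry of $\mu$ and \eqref{eq:green}. In
the language of \cite{DMS}, we prove that the matrices
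$(\one_{g=h}+\ep e^{-\delta d(go,ho)})$ are inverse $M$-matrices.

Word metrics are in general not strongly hyperbolic, and our results do not
cover them. Remark \ref{rem:word} shows that \eqref{eq:green} can fail for a
word metric.

\section{Regularity of spaces and orbits}

We write $|x|=d(o,x)$ and
$(x\cdot y)_w=\frac12(d(x,w)+d(y,w)-d(x,y))$. Inside distances and Gromov
products, a group element $z$ stands for the point $zo$.

\subsection{Strong hyperbolicity}

Following \cite{NS}, $X$ is \emph{strongly hyperbolic} if there is $a>0$ such
that
$$e^{-a(x\cdot z)_w}\le e^{-a(x\cdot y)_w}+e^{-a(y\cdot z)_w}
\qquad(x,y,z,w\in X).$$
With $E(x,y)=e^{a\,d(x,y)/2}$, this is the inequality
\begin{equation}\label{eq:ptolemy}
E(x,z)E(y,w)\le E(x,y)E(z,w)+E(y,z)E(x,w).
\end{equation}
It implies Gromov hyperbolicity, in the form
\begin{equation}\label{eq:hyp}
(x\cdot z)_w\ge\min\{(x\cdot y)_w,(y\cdot z)_w\}-a^{-1}\log2 .
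\end{equation}

The space $X$ is \emph{roughly geodesic} if there is $c\ge1$ such that any two
points are the ends of a sequence $y_0,\dots,y_m$ with
$\big|d(y_i,y_j)-|i-j|\big|\le c$ for all $i,j$. We call such a sequence a
\emph{rough geodesic}. The next lemma locates the place where a path to $z$
branches off. It is proved in Appendix \ref{app:A}.

\begin{lemma}\label{lem:branch}
There is $L\ge2c+1$, depending only on $a$ and $c$, with the following property.
If $y_0,\dots,y_m$ is a rough geodesic from $o$ to $y$ and $z\in X$, then for
some $j$,
$$(o\cdot z)_{y_j}\le L,\qquad d(y_j,z)\le(o\cdot y)_z+L,\qquad
\big|m-j-(o\cdot z)_y\big|\le L .$$
\end{lemma}

\subsection{Growth of orbits}

Let $N(r)=\#\{g\in\Ga:|g|\le r\}$.

\begin{definition}\label{def:regular}
An isometric action of a countable group $\Ga$ on $X$ is \emph{regular} if $X$ is
roughly geodesic and strongly hyperbolic, $0<\delta<\infty$, and
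$N(r)\le C_0e^{\delta r}$ for some $C_0$ and all $r\ge0$. It is
\emph{quasiconvex} if in addition $\Ga o$ is roughly geodesic.
\end{definition}

The following actions are regular.
\begin{itemize}
\item[(I)] $X$ is a proper CAT($-1$) space and $\Ga$ is non-elementary and
discrete, with $\delta<\infty$. Here $X$ is strongly hyperbolic with $a=1$
\cite{NS}, and the bound on $N$ is a standard consequence of Sullivan's shadow
lemma \cite[Chapitre 1]{Ro}.
\item[(II)] $X=\Ga$ is a non-elementary hyperbolic group with a metric as in
Corollary \ref{cor:metric}. Such a metric is roughly geodesic and has
$N(r)\asymp e^{\delta r}$ \cite{Co,BHM}. This action is quasiconvex.
\end{itemize}

From now on the action is regular. If it is quasiconvex, we replace $X$ by
$\Ga o$, which changes none of the statements to be proved. In that case, cutting
rough geodesics into pieces shows that $\Ga$ is finitely generated and that $|g|$
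is quasi-isometric to word length. So $\Ga$ is a hyperbolic group, and it is
non-elementary because $\delta>0$. The same cutting gives
$N(kr)\le N(r+C)^k$ for all integers $k\ge1$. Hence $N(r+C)\ge e^{\delta r}$, and
$\Ga$ is of divergence type.

The next estimate is uniform even for points far from the orbit. It is what
allows us to dispense with cocompactness.

\begin{lemma}\label{lem:M}
$M:=\sup_{p\in X}\sum_{z\in\Ga}e^{-2\delta d(p,z)}$ is finite.
\end{lemma}

\begin{proof}
Let $t=d(p,\Ga o)$ and choose $z_0$ with $d(p,z_0)\le t+1$. If
$t+i\le d(p,z)<t+i+1$, then $|z_0^{-1}z|\le 2t+i+2$. So the sum is at most
$$\sum_{i\ge0}C_0e^{\delta(2t+i+2)}e^{-2\delta(t+i)}
=C_0e^{2\delta}\sum_{i\ge0}e^{-\delta i}. \qedhere$$
\end{proof}

\section{Spikes}

\begin{definition}
The \emph{spike} of $z\in\Ga$ is the function $k_z:X\to(0,1]$ given by
$$k_z(y)=e^{-2\delta(o\cdot y)_z}=
\frac{e^{-\delta|z|}\,e^{-\delta d(z,y)}}{e^{-\delta|y|}} .$$
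\end{definition}

In case (I), as $y$ tends to a boundary point, $k_z(y)$ tends to
$e^{-\delta|z|}\,dz\nu_o/d\nu_o$. These boundary values are the spikes of
\cite{CM2} for a constant potential. We need two properties. The first bounds
how much a spike can drop when $y$ moves to $y'$. The bound depends on $y'$ only
through $(o\cdot y')_y$, so $y'$ may lie arbitrarily far beyond $y$.

\begin{lemma}\label{lem:drop}
Put $w_z(y)=k_z(y)\,e^{-a(o\cdot z)_y}$ and $A=2\delta e^{aL}/a$. If
$(o\cdot y')_y\le L$, then
$$k_z(y)-k_z(y')\le A\,w_z(y)\qquad\text{for all } z\in\Ga .$$
\end{lemma}

\begin{proof}
We have $k_z(y')=k_z(y)e^{-\delta D}$, where $D=|y|+d(z,y')-|y'|-d(z,y)$. By
\eqref{eq:ptolemy},
$$E(o,y)E(z,y')\le E(o,y')E(z,y)+E(o,z)E(y,y').$$
Divide by the first term on the right, and use
$$|z|+d(y,y')-|y'|-d(z,y)=2(o\cdot y')_y-2(o\cdot z)_y.$$
This gives $e^{aD/2}\le1+e^{aL-a(o\cdot z)_y}$, so
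$D\le(2/a)e^{aL-a(o\cdot z)_y}$. Now apply $1-e^{-\delta D}\le\delta D$.
\end{proof}

The second property says that spikes have bounded overlap per unit length along
a geodesic.

\begin{lemma}\label{lem:sum}
There is $B<\infty$ such that for all $y\in X$,
$$\sum_{z\in\Ga}k_z(y)\,e^{-\frac a2(o\cdot z)_y}\le B,\qquad
\sum_{z\in\Ga}k_z(y)\le B(1+|y|).$$
\end{lemma}

\begin{proof}
Take a rough geodesic $y_0,\dots,y_m$ from $o$ to $y$, and assign to each $z$ an
index $j$ as in Lemma \ref{lem:branch}. Then
$$k_z(y)\le e^{2\delta L}e^{-2\delta d(y_j,z)},\qquad
e^{-\frac a2(o\cdot z)_y}\le e^{\frac a2L}e^{-\frac a2(m-j)}.$$
By Lemma \ref{lem:M}, the $z$ with a given index contribute at most
$e^{2\delta L}M$ to $\sum_z k_z(y)$. Sum over $j$, using $m\le|y|+c$ for the
second inequality.
\end{proof}

Put $\varphi(g)=e^{-\delta|g|}$. Since
$\varphi*\varphi(g)=\varphi(g)\sum_zk_z(g)$, Lemma \ref{lem:sum} gives
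\begin{equation}\label{eq:triple}
\varphi*\varphi(g)\le B(1+|g|)\varphi(g),\qquad
\varphi*\varphi*\varphi(g)\le Be^{\delta|g|}\sum_z(1+|z|)e^{-2\delta|z|}<\infty .
\end{equation}

\section{Basis Theorem.}

We now write the constant function $1$ as a positive sum of spikes plus a
positive remainder $R$, in such a way that the coefficient of $k_z$ is $\ep R(z)$.

\begin{theorem}\label{thm:basis}
There are $\ep_0>0$ and $C_1<\infty$ such that for $0<\ep\le\ep_0$ there is a
function $R:\Ga\to(0,1]$ with $R(g)=R(g^{-1})$ and
\begin{equation}\label{eq:basis}
1=R(g)+\ep\sum_{z\in\Ga}R(z)\,k_z(g)\qquad(g\in\Ga).
\end{equation}
Moreover,
\begin{equation}\label{eq:reg}
R(g')\le e^{a/2}R(g)\ \text{ if }\ (o\cdot g')_g\le L,
\qquad\quad \sum_{z\in\Ga}R(z)\,w_z(g)\le C_1R(g).
\end{equation}
\end{theorem}

We first work with a finite set $F\subset\Ga$ containing $e$. For each $z\in F$
choose a rough geodesic from $o$ to $zo$, and let $Y$ be the finite set of all
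their points. Every point of $Y$ is joined to $o$ by a rough geodesic in $Y$.
Call a function $R$ on $X$ \emph{tame} if it is positive on $Y$ and
$$R(y')\le e^{a/2}R(y)\qquad\text{whenever } y,y'\in Y \text{ and }
(o\cdot y')_y\le L .$$
Consecutive points of a rough geodesic are at distance at most $1+c\le L$, and
$(o\cdot y')_y\le d(y,y')$. So along a rough geodesic in $Y$, a tame function
changes by a factor of at most $e^{a/2}$ at each step, in either direction.

The key proposition says that a tame remainder satisfies a better bound than the
one which defines tameness.

\begin{proposition}\label{prop:key}
Let $C_1=Be^{a(L+1)/2}$. Suppose that $u\ge0$, that $R$ is tame, and that
\begin{equation}\label{eq:finite}
R(y)=1-u\sum_{z\in F}R(zo)\,k_z(y)\qquad(y\in X).
\end{equation}
Then for all $y,y'\in Y$ with $(o\cdot y')_y\le L$,
$$\sum_{z\in F}R(zo)\,w_z(y)\le C_1R(y),\qquad R(y')\le(1+AC_1u)\,R(y).$$
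\end{proposition}

\begin{proof}
Let $y_0,\dots,y_m$ be a rough geodesic in $Y$ from $o$ to $y$. Given $z\in F$,
take $j$ from Lemma \ref{lem:branch}. By tameness,
$$R(zo)\le e^{a/2}R(y_j)\le e^{\frac a2(m-j+1)}R(y)
\le e^{\frac a2(L+1)}\,e^{\frac a2(o\cdot z)_y}R(y).$$
Multiply by $w_z(y)$ and sum. Lemma \ref{lem:sum} gives the first inequality. By
\eqref{eq:finite} and Lemma \ref{lem:drop},
$$R(y')-R(y)=u\sum_{z\in F}R(zo)\big(k_z(y)-k_z(y')\big)\le uAC_1R(y). \qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:basis}]
Choose $\ep_0$ with $1+AC_1\ep_0<e^{a/2}$ and $\ep_0M\le\frac12$. It does not
depend on $F$.

\emph{Step 1: finitely many spikes.} Consider the linear system
$$r(g)+u\sum_{z\in F}r(z)k_z(g)=1\qquad(g\in F).$$
For small $u$ it has a unique solution $r_u$. This is a rational function of $u$,
and it solves the system at every $u$ which is not a pole. For such $u$ put
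$R_u=1-u\sum_{z\in F}r_u(z)k_z$. Then $R_u(zo)=r_u(z)$ for $z\in F$, so $R_u$
satisfies \eqref{eq:finite}.

Let $J$ be the set of $v\in[0,\ep_0]$ such that, for all $u\in[0,v]$, there is no
pole at $u$ and $R_u$ is tame. It contains $0$, since $R_0=1$. It is relatively
open: at a point of $J$, Proposition \ref{prop:key} shows that the finitely many
inequalities defining tameness are all strict.

To see that $J$ is closed, note that $0<r_u\le1$ for $u\in J$. So $\sup J$ is not
a pole. Since $k_z(o)=e^{-2\delta|z|}$, we also have
$R_u(o)\ge1-uM\ge\frac12$. Following a rough geodesic from $o$ gives
\begin{equation}\label{eq:lower}
R_u(y)\ge\tfrac12e^{-\frac a2(|y|+c)}\qquad(y\in Y,\ u\in J).
\end{equation}
Hence tameness passes to the limit, and $J=[0,\ep_0]$. Fix $\ep\in(0,\ep_0]$, and
write $r^F$ for the solution at $u=\ep$.

\emph{Step 2: symmetry.} Let $\Phi(x,y)=\varphi(x^{-1}y)$, and let $\Phi_F$ be its
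restriction to $F\times F$. For $x,y\in F$ put
$$K_F(x,y)=\varphi(x^{-1}y)\,r^{x^{-1}F}(x^{-1}y).$$
Then $0<K_F\le\Phi_F$. Multiplying the system for $x^{-1}F$ by
$\varphi(x^{-1}y)$ gives
$$K_F+\ep K_F\Phi_F=\Phi_F,\qquad\text{that is,}\qquad
(I-\ep K_F)(I+\ep\Phi_F)=I .$$
Since $\Phi_F$ is a symmetric matrix, so is $K_F$.

\emph{Step 3: all spikes.} Let $F$ increase to $\Ga$, and pass to a subsequence
along which $K_F$ converges pointwise to a kernel $K$. By \eqref{eq:triple} and
dominated convergence,
\begin{equation}\label{eq:K}
K \text{ is symmetric},\qquad 0\le K\le\Phi,\qquad K+\ep K\Phi=\Phi .
\end{equation}
These conditions determine $K$. Indeed, if $K'$ also satisfies them, then
$(I+\ep\Phi)(I-\ep K')=I$ by transposition. The product
$(I-\ep K)(I+\ep\Phi)(I-\ep K')$ converges absolutely by \eqref{eq:triple}, and
its two bracketings give $K=K'$.

Left translates of $K$ satisfy \eqref{eq:K}, so $K(x,y)=K(e,x^{-1}y)$. Put
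$R(g)=K(e,g)/\varphi(g)=\lim_F r^F(g)$. It is positive by \eqref{eq:lower}, and
$R(g)=R(g^{-1})$ because $K$ is symmetric and invariant. Equation
\eqref{eq:basis} is a restatement of the identity in \eqref{eq:K}. Finally,
\eqref{eq:reg} follows from tameness, Proposition \ref{prop:key} and Fatou's
lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Put $\mu=\ep\varphi R$ and $G=\one_e+\ep\varphi$. The measure $\mu$ is symmetric
and everywhere positive. Equation \eqref{eq:basis} says
$\mu+\ep\,\mu*\varphi=\ep\varphi$. Together with symmetry, this gives
$$G=\one_e+\mu*G=\one_e+G*\mu .$$
Iterating, $G=\sum_{j<n}\mu^{*j}+\mu^{*n}*G$. So $\mu^{*n}*G$ decreases to a
function $h$ with $0\le h\le G$ and $G=G_\mu+h$. By dominated convergence,
$\mu*h=h$. Therefore
$$G*h=(\one_e+G*\mu)*h=h+G*h .$$
Since $G*h\le G*G<\infty$ by \eqref{eq:triple}, we get $h=0$. This proves
\eqref{eq:green}.

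Let $m$ be the mass of $\mu$. Suppose $m>1$. Then
$m_t=\sum_g\mu(g)e^{-t|g|}>1$ for some $t>0$. The triangle inequality gives
$$1+\ep P_\Ga(\delta+t)=\sum_gG_\mu(g)e^{-t|g|}\ge\sum_{n\ge0} m_t^n=\infty,$$
which contradicts the definition of $\delta$. So $m\le1$. Summing
\eqref{eq:green} gives $\sum_nm^n=1+\ep P_\Ga(\delta)$, so $m=1$ exactly when
$P_\Ga(\delta)=\infty$.

In the quasiconvex case $\Ga$ is of divergence type, and the decay of $\mu$ is
Proposition \ref{prop:decay} in Appendix \ref{app:B}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
Take $\mu$ from Theorem \ref{thm:main2}. The walk is irreducible and transient.
For $h\notin\{e,g\}$ its Martin kernel is
$$\frac{G_\mu(g^{-1}h)}{G_\mu(h)}=e^{-\delta(d(go,ho)-d(o,ho))}.$$
As $ho\to\xi\in\Lambda$, this converges to $e^{-\delta\beta_\xi(go)}$, where
$\beta_\xi(x)=|x|-2(x\cdot\xi)_o$ is the Busemann function. Distinct points
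$\xi,\eta\in\Lambda$ give distinct limits, because
$\beta_\xi(g_no)-\beta_\eta(g_no)\to-\infty$ when $g_no\to\xi$. Since
$\Ga o\cup\Lambda$ is compact, the Martin boundary is $\Lambda$.

We now use Martin boundary theory for irreducible transient chains
\cite[Chapter 7]{Wo2}. The walk converges almost surely to the Martin boundary.
That boundary, with the law $\nu$ of the limit, is the Poisson boundary. The law
$g\nu$ of the limit of the walk started at $g$ has the Martin kernel as its
density with respect to $\nu$. Thus
$dg\nu/d\nu(\xi)=e^{-\delta\beta_\xi(go)}$, so $\nu$ is a conformal probability
measure of dimension $\delta$. For a group of divergence type, the only such
measure is $\nu_o$ \cite[Corollaire 1.8]{Ro}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:metric}]
Apply Theorem \ref{thm:main2} in case (II), with $\ep=1/(e^K-1)$. By
\eqref{eq:green}, $d_\mu(g,h)=\delta\,d(g,h)+\log(1+1/\ep)$ for $g\ne h$. The
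decay of $\mu$ and the bound on $N$ give the exponential moment.
\end{proof}

\begin{remark}\label{rem:word}
Gromov hyperbolicity is not enough for \eqref{eq:green}. Give
$F_2\times\Z/2$ the word metric $|(g,j)|=|g|+j$, $j\in\{0,1\}$, so that
$\delta=\log3$. On $F_2$ we have $3^{-|\cdot|}=\frac23(I-P)^{-1}$, where $P$ is
the simple random walk. If $\mu$ satisfied \eqref{eq:green}, then
$\mu_\pm(g)=\mu(g,0)\pm\mu(g,1)$ would satisfy
$$(I-\mu_\pm)\big(I+\kappa_\pm(I-P)^{-1}\big)=I,\qquad
\kappa_\pm=\tfrac23\big(1\pm\tfrac13\big)\ep .$$
By the uniqueness argument of Step 3,
$\mu_\pm=\kappa_\pm((1+\kappa_\pm)I-P)^{-1}$. These resolvents are positive
multiples of $\theta_\pm^{|g|}$ with $\theta_+<\theta_-$. Hence $\mu(g,1)<0$ for
large $|g|$, whatever the value of $\ep$.
\end{remark}

\section{Poincar\'e series of subgroups}

Fix $\mu$ as in Theorem \ref{thm:main2}, and let $H\le\Ga$. For a finite
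symmetric measure $\sigma$ on $\Ga$, of mass $\norm{\sigma}_1$, and for
$f\in\ell^2(H\backslash\Ga)$, put
$$T_\sigma f(x)=\sum_g\sigma(g)f(xg),\qquad
\E_\sigma(f)=\frac12\sum_{x,g}\sigma(g)\big(f(x)-f(xg)\big)^2 .$$
Then $T_\sigma$ is self-adjoint with nonnegative entries, and
$$\langle(I-T_\sigma)f,f\rangle=(1-\norm{\sigma}_1)\norm f^2+\E_\sigma(f).$$
We use two standard facts (see \cite{Wo1}). The first is the Dirichlet
principle: if $\norm\sigma_1\le1$, then
\begin{equation}\label{eq:dirichlet}
\sum_{n\ge0}\sigma^{*n}(H)=\sup_{f(H)\ne0}
\frac{f(H)^2}{(1-\norm\sigma_1)\norm f^2+\E_\sigma(f)}\ \in(0,\infty].
\end{equation}
Here $f(H)$ is the value of $f$ at the trivial coset. The second is that, if
$\sigma$ is a probability measure with generating support,
\begin{equation}\label{eq:radius}
\limsup_n\sigma^{*n}(H)^{1/n}=\norm{T_\sigma}
=1-\inf_{f\ne0}\E_\sigma(f)/\norm f^2 .
\end{equation}
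The link with Poincar\'e series is \eqref{eq:green}, which gives, for all real $t$,
\begin{equation}\label{eq:link}
1+\ep P_H(\delta+t)=\sum_{n\ge0}\sum_{h\in H}\mu^{*n}(h)\,e^{-t|h|}.
\end{equation}
For a finite symmetric set $S$, we write $\E_S$ for the form of the uniform
probability measure on $S$.

\begin{proof}[Proof of Theorem \ref{thm:normal}]
Since $P_\Ga(\delta)\ge P_H(\delta)=\infty$, the measure $\mu$ is a probability
measure. By \eqref{eq:link} and \eqref{eq:dirichlet}, the ratio
$f(H)^2/\E_\mu(f)$ is unbounded. Let $S$ be a finite symmetric generating set of
$\Ga_0$. Since $\mu$ is positive on $S$, we have $\E_S\le C\E_\mu$. Restricting
$f$ to the $\Ga_0$-orbit of the trivial coset can only decrease $\E_S(f)$. That
orbit is $(H\cap\Ga_0)\backslash\Ga_0$, so its Schreier graph is recurrent by
\eqref{eq:dirichlet}.

If $H$ is normal, every finitely generated subgroup of $\Ga/H$ is the image of
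some $\Ga_0$, and so has a recurrent Cayley graph. By Varopoulos' theorem
\cite[Theorem 3.24]{Wo1}, such a group is virtually $\Z^k$ with $k\le2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cogrowth}]
Let $S$ be the generating set and $|g|_S$ the word length. No constant below
depends on $H$. The triangle inequality in $\ell^2$ gives
$$\norm{f-f(\cdot\,g)}^2\le|g|_S^2\,\max_{b\in S}\norm{f-f(\cdot\,b)}^2.$$
Since $\mu$ has a finite second moment and is positive on $S$, it follows that
\begin{equation}\label{eq:forms}
\E_\mu\asymp\E_S,\qquad\text{and so}\qquad 1-\norm{T_\mu}\asymp1-\rho_H .
\end{equation}

The group $\Ga$ is nonamenable. By Kesten's theorem, convolution by $\mu$ has
norm $\rho<1$ on $\ell^2(\Ga)$. Choose $\ell>0$ with
$\theta=e^{\delta\ell/2}\rho<1$. By Cauchy--Schwarz,
\begin{equation}\label{eq:escape}
\mu^{*n}\{g:|g|\le\ell n\}\le N(\ell n)^{1/2}\rho^n\le C\theta^n .
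\end{equation}

(1) Let $0\le t\le1$, and put $Q(t)=\sup_f f(H)^2/(t\norm f^2+\E_S(f))$. By
\eqref{eq:dirichlet},
$$\sum_n(1+t)^{-n}p_n(H)=(1+t)Q(t).$$
In particular $Q(t)\ge\frac12$. From \eqref{eq:link} and \eqref{eq:escape},
$$\ep P_H(\delta+t)\le\sum_ne^{-t\ell n}\mu^{*n}(H)+C\sum_n\theta^n .$$
Apply \eqref{eq:dirichlet} to $e^{-t\ell}\mu$ and use \eqref{eq:forms}. This
bounds the right side by $CQ(t)$.

For the lower bound, let $\sigma(g)=\mu(g)e^{-t|g|}$. This measure is symmetric,
with $0\le 1-\norm\sigma_1\le Ct$ and $\E_\sigma\le\E_\mu\le C\E_S$. The triangle
inequality gives $\sigma^{*n}(g)\le\mu^{*n}(g)e^{-t|g|}$. Since $P_H\ge1$,
$$(1+\ep)P_H(\delta+t)\ge1+\ep P_H(\delta+t)\ge\sum_n\sigma^{*n}(H)\ge Q(t)/C .$$

(2) Write $\lambda=\norm{T_\mu}$. By \eqref{eq:forms} it is enough to show that
$\delta-\delta_H\asymp1-\lambda$. Let $0<t\le t_0=\min\{\alpha/2,\delta\}$, and
now put $\sigma(g)=\mu(g)e^{t|g|}$. The decay of $\mu$ gives
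$\norm{\sigma-\mu}_1\le C_2t$, so $\norm{T_\sigma}\le\lambda+C_2t$. Since
$\mu^{*n}(g)e^{t|g|}\le\sigma^{*n}(g)$, equation \eqref{eq:link} gives
$$\ep P_H(\delta-t)\le\sum_n(\lambda+C_2t)^n .$$
Therefore $\delta-\delta_H\ge\min\{t_0,(1-\lambda)/C_2\}\ge(1-\lambda)/C$.

For the opposite inequality, suppose first that $\lambda>\theta$. For $t>0$,
\eqref{eq:link} and \eqref{eq:escape} give
$$1+\ep P_H(\delta-t)\ge\sum_ne^{t\ell n}\max\{\mu^{*n}(H)-C\theta^n,0\}.$$
By \eqref{eq:radius}, this diverges when $e^{t\ell}\lambda>1$. So
$$\delta-\delta_H\le\ell^{-1}\log(1/\lambda)\le(1-\lambda)/(\ell\theta).$$
If $\lambda\le\theta$, then
$\delta-\delta_H\le\delta\le\delta(1-\lambda)/(1-\theta)$.
\end{proof}

\appendix

\section{Rough geodesics}\label{app:A}

\begin{proof}[Proof of Lemma \ref{lem:branch}]
Below, $O(1)$ depends only on $a$ and $c$. Put $q=(y\cdot z)_o$. Then
$$0\le q\le|y|\le m+c,\qquad (o\cdot z)_y=|y|-q,\qquad (o\cdot y)_z=|z|-q .$$
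Let $j=\min\{m,\lfloor q\rfloor\}$, so that $|j-q|\le c+1$. Since
$\big||y|-m\big|\le c$, we get $m-j=(o\cdot z)_y+O(1)$. This is the third
assertion.

The rough geodesic inequalities give $|y_j|=q+O(1)$ and
$(y_j\cdot y)_o\ge j-\frac32c$. By \eqref{eq:hyp},
$(y_j\cdot z)_o\ge q-O(1)$. Therefore
\begin{align*}
(o\cdot z)_{y_j}&=|y_j|-(y_j\cdot z)_o\le O(1),\\
d(y_j,z)&=|y_j|+|z|-2(y_j\cdot z)_o\le|z|-q+O(1).
\end{align*}
These are the other two assertions.
\end{proof}

\section{Decay of the remainder.}\label{app:B}

\begin{proposition}\label{prop:decay}
If the action is quasiconvex, the function $R$ of Theorem \ref{thm:basis}
satisfies $R(g)\le Ce^{-\alpha|g|}$ for some $C,\alpha>0$ depending on $\ep$.
\end{proposition}

\begin{proof}
Recall that $X=\Ga o$. Choose $g_0=e,\dots,g_m=g$ whose orbit points form a rough
geodesic, and put $R_j=R(g_j)$. A group element occurs at most $c+1$ times in
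this sequence. For $i\le j\le m$ the rough geodesic inequalities give
$$(o\cdot g_j)_{g_i}\le\tfrac32c\le L,\qquad
(o\cdot g_i)_{g_j}\ge j-i-\tfrac32c .$$
Hence $k_{g_j}(g_m)\ge e^{-3\delta c}$. Also, there is an integer $D\ge1$,
depending only on $\delta$ and $c$, such that
$k_{g_j}(g_i)\le\frac12e^{-3\delta c}$ whenever $j\ge i+D$.

By \eqref{eq:basis},
$$R_i\ge R_i-R_m=\ep\sum_{z\in\Ga}R(z)\big(k_z(g_m)-k_z(g_i)\big).$$
If $z=g_j$ with $j\ge i+D$, the difference in parentheses is at least
$\frac12e^{-3\delta c}$. For all other $z$ it is at least $-Aw_z(g_i)$, by Lemma
\ref{lem:drop}. Using \eqref{eq:reg}, we obtain
$$R_i\ge\frac{\ep\,e^{-3\delta c}}{2(c+1)}\sum_{j=i+D}^mR_j-\ep AC_1R_i .$$
For $i\le j<i+D$ we have $R_j\le e^{a/2}R_i$, again by \eqref{eq:reg}. So the
tails $\tau_i=\sum_{j=i}^mR_j$ satisfy $\tau_i\le C_3R_i$, with $C_3>1$
independent of $g$ and $i$. Then
$\tau_{i+1}=\tau_i-R_i\le(1-1/C_3)\tau_i$, and $\tau_0\le C_3$. Thus
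$R(g)=\tau_m\le C_3(1-1/C_3)^m$, and $m\ge|g|-c$.
\end{proof}

\begin{thebibliography}{CDST}

\bibitem[BL]{BL} W. Ballmann and F. Ledrappier, \emph{Discretization of positive
harmonic functions on Riemannian manifolds and Martin boundary}, S\'emin. Congr.
1, Soc. Math. France, 1996, 77--92.

\bibitem[Be]{Be} T. B\'enard, \emph{Proof of the singularity conjecture for
discrete subgroups of $\mathrm{SL}_2(\mathbb R)$}, arXiv:2609.17506.

\bibitem[BHM]{BHM} S. Blach\`ere, P. Ha\"issinsky and P. Mathieu, \emph{Harmonic
measures versus quasiconformal measures for hyperbolic groups}, Ann. Sci. \'Ec.
Norm. Sup\'er. 44 (2011).

\bibitem[Br]{Br} R. Brooks, \emph{The bottom of the spectrum of a Riemannian
covering}, J. Reine Angew. Math. 357 (1985).

\bibitem[CMR]{CMR} S. Cantrell, D. Mart\'inez-Granado and E. Reyes, \emph{A
geometric correspondence for reparameterizations of geodesic flows},
arXiv:2605.02585.

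\bibitem[CM1]{CM1} C. Connell and R. Muchnik, \emph{Harmonicity of quasiconformal
measures and Poisson boundaries of hyperbolic spaces}, Geom. Funct. Anal. 17
(2007).

\bibitem[CM2]{CM2} C. Connell and R. Muchnik, \emph{Harmonicity of Gibbs
measures}, Duke Math. J. 137 (2007).

\bibitem[Co]{Co} M. Coornaert, \emph{Mesures de Patterson--Sullivan sur le bord
d'un espace hyperbolique au sens de Gromov}, Pacific J. Math. 159 (1993).

\bibitem[CDS]{CDS} R. Coulon, F. Dal'Bo and A. Sambusetti, \emph{Growth gap in
hyperbolic groups and amenability}, Geom. Funct. Anal. 28 (2018).

\bibitem[CDST]{CDST} R. Coulon, R. Dougall, B. Schapira and S. Tapie,
\emph{Twisted Patterson--Sullivan measures and applications to amenability and
coverings}, Mem. Amer. Math. Soc. (2025).

\bibitem[DMS]{DMS} C. Dellacherie, S. Mart\'inez and J. San Mart\'in,
\emph{Inverse $M$-matrices and ultrametric matrices}, Lecture Notes in Math.
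2118, Springer, 2014.

\bibitem[Do]{Do} R. Dougall, \emph{Critical exponents of normal subgroups, the
spectrum of group extended transfer operators, and Kazhdan distance}, Adv. Math.
349 (2019).

\bibitem[Gr]{Gr} R. Grigorchuk, \emph{Symmetrical random walks on discrete
groups}, in Multicomponent random systems, Dekker, 1980.

\bibitem[Ja]{Ja} J. Jaerisch, \emph{Recurrence and pressure for group
extensions}, Ergodic Theory Dynam. Systems 36 (2016).

\bibitem[Ka]{Ka} V. Kaimanovich, \emph{Ergodicity of harmonic invariant measures
for the geodesic flow on hyperbolic spaces}, J. Reine Angew. Math. 455 (1994).

\bibitem[KT]{KT} P. Kosenko and G. Tiozzo, \emph{Singularity of harmonic measure
for finitely supported random walks}, arXiv:2609.19115.

\bibitem[LNP]{LNP} J. Li, F. Naud and W. Pan, \emph{Kleinian Schottky groups,
Patterson--Sullivan measures, and Fourier decay}, Duke Math. J. 170 (2021).

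\bibitem[LS]{LS} T. Lyons and D. Sullivan, \emph{Function theory, random paths
and covering spaces}, J. Differential Geom. 19 (1984).

\bibitem[NS]{NS} B. Nica and J. \v Spakula, \emph{Strong hyperbolicity}, Groups
Geom. Dyn. 10 (2016).

\bibitem[PS]{PS} M. Pollicott and R. Sharp, \emph{Orbit counting for some
discrete groups acting on simply connected manifolds with negative curvature},
Invent. Math. 117 (1994).

\bibitem[Re]{Re} M. Rees, \emph{Checking ergodicity of some geodesic flows with
infinite Gibbs measure}, Ergodic Theory Dynam. Systems 1 (1981).

\bibitem[Ro]{Ro} T. Roblin, \emph{Ergodicit\'e et \'equidistribution en courbure
n\'egative}, M\'em. Soc. Math. Fr. 95 (2003).

\bibitem[Su]{Su} D. Sullivan, \emph{Related aspects of positivity in Riemannian
geometry}, J. Differential Geom. 25 (1987).

\bibitem[Wo1]{Wo1} W. Woess, \emph{Random walks on infinite graphs and groups},
Cambridge Univ. Press, 2000.

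\bibitem[Wo2]{Wo2} W. Woess, \emph{Denumerable Markov chains}, European
Mathematical Society, 2009.

\end{thebibliography}

\end{document}
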